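\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
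\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PGL}{PGL}

\title{Hyperbolic curves from metabelian quotients\\ of their fundamental groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H30; Secondary 11G20, 14G32, 20E18}
\keywords{anabelian geometry, $m$-step solvable Grothendieck conjecture, twisted Alexander module, regularity}

\begin{document}

\begin{abstract}
We prove that a hyperbolic curve over a finitely generated field of characteristic zero is determined by the geometrically metabelian quotient of its \'etale fundamental group, unless it is a once-punctured elliptic curve. Up to Frobenius twists, the same holds over finite fields, and for non-isotrivial curves over finitely generated fields of positive characteristic. For the proof, we view a curve over a finite field as a mapping torus and show that its twisted Alexander modules force isomorphisms to be regular; we also show that these modules detect specialization maps. As an application, we settle the $m$-step solvable Grothendieck conjecture in characteristic zero: it holds for every $m\geq 2$, except that once-punctured elliptic curves need exactly three steps.
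\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\setcounter{subsection}{-1}

\subsection{Overview}
This paper determines how many steps of the derived series of the geometric fundamental group are needed to recover a hyperbolic curve.

Let $K$ be a field with absolute Galois group $G_K$. A \emph{curve of type $(g,r)$} over $K$ is $U=X-S$, where $X$ is a smooth, projective, geometrically connected curve of genus $g$ and $S\subset X$ is finite \'etale of degree $r$ over $K$. It is \emph{hyperbolic} if $2g-2+r>0$. Its tame fundamental group is an extension
\[1\to\Delta\to\pi_1^{t}(U)\to G_K\to 1.\]
Write $\Delta=\Delta^{[0]}\supset\Delta^{[1]}\supset\cdots$ for the closed derived series, and put
\[\Pi^m(U)=\pi_1^t(U)/\Delta^{[m]},\qquad A(U)=\Delta^{\ab}.\]
Our main result is the following: \emph{over a finitely generated field of characteristic zero, the extension $\Pi^2(U)\to G_K$ determines the hyperbolic curve $U$, provided that $(g,r)\neq(1,1)$} (Theorem \ref{thm:zero}). The proviso is necessary (Corollary \ref{cor:steps}).

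The method comes from 3-manifold topology. Cheetham-West, Ma, Ueki and Yao \cite{CMUY} recover polynomial invariants of a fibered hyperbolic 3-manifold from the finite quotients of its group. They observe that an isomorphism of profinite completions identifies the completed twisted Alexander modules. Following Liu \cite{Liu}, they use twisted Lefschetz numbers to match closed orbits and punctures. A regularity theorem then turns the profinite identification into an integral one.

A curve over a finite field behaves like the mapping torus of the Frobenius, with closed points as closed orbits. We carry the method over to this setting, with two changes. First, we twist only by abelian covers, so that \emph{all the Alexander modules we use are subquotients of $\Pi^2(U)$}. Second, regularity is our conclusion rather than an input: \emph{the matching of closed orbits forces the isomorphism on first homology to come from an isomorphism of curves} (Theorem \ref{thm:regular}). To reach number fields, we prove that \emph{the same modules detect the specialization map at a place of good reduction} (Proposition \ref{prop:sp}).

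\subsection{Solvable anabelian geometry}
Grothendieck conjectured that $\pi_1(U)\to G_K$ determines a hyperbolic curve $U$ over a finitely generated field of characteristic zero. This was proved by Nakamura in genus zero, by Tamagawa \cite{Tam} for affine curves, and by Mochizuki \cite{Moc99} in general. Versions in positive characteristic are due to Tamagawa \cite{Tam}, Stix \cite{Stix} and Mochizuki \cite{Moc07}.

The \emph{$m$-step solvable Grothendieck conjecture} asks for the same conclusion from $\Pi^m(U)\to G_K$, for $m\geq2$; see \cite{Yam24}. The case $m=2$ is the strongest. Nakamura \cite{Nak} proved it for four-punctured lines over certain number fields, and Yamaguchi \cite{Yam0} proved it in genus zero.

In positive genus, the best results known to us are as follows. Mochizuki \cite{Moc99} proved the case $m\geq5$ over sub-$p$-adic fields. Yamaguchi \cite{Yam24} treated affine curves, with $m\geq3$ over finite fields and $m\geq5$ over finitely generated fields; his bounds improve to $m\geq2$ and $m\geq4$ when $r\geq3$. We know of no earlier result with $m\leq3$ for curves of positive genus over number fields.

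\subsection{Regularity over finite fields}
For curves $U_1,U_2$ over $K$, we write $\Pi_i^m$, $A_i$ and $\ol U_i$ for $\Pi^m(U_i)$, $A(U_i)$ and $U_i\otimes\ol K$. An isomorphism $\Phi:\Pi^2_1\to\Pi^2_2$ over $G_K$ induces an isomorphism $\Phi_*:A_1\to A_2$. Borrowing a term of Boileau--Friedl \cite{BF}, we call $\Phi$ \emph{regular} if $\Phi_*$ is induced by an isomorphism of schemes $\ol U_1\to\ol U_2$.

\begin{theorem}\label{thm:finite}
Let $U_1,U_2$ be hyperbolic curves over a finite field $k$, with $U_1$ not of type $(1,1)$. Then every isomorphism $\Phi:\Pi_1^2\to\Pi_2^2$ over $G_k$ is regular. The isomorphism $\ol U_1\to\ol U_2$ inducing $\Phi_*$ is unique, and descends to an isomorphism of schemes $U_1\to U_2$.
\end{theorem}

The closest earlier work is that of Booher--Voloch \cite{BV}. They recover a proper curve from the $L$-functions of its unramified characters over all constant field extensions, by means of a theorem of Zilber \cite{Zil}, and so reprove the Grothendieck conjecture for such curves. For $g\geq2$ we follow their argument, having shown that $\Pi^2$ contains all of its input. For $g\leq1$ we give an elementary argument in $\PGL_2$ instead. An extension of Zilber's theorem to generalized Jacobians has been announced in \cite{CDH}; we do not use it.

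\subsection{Finitely generated fields}

\begin{theorem}\label{thm:zero}
Let $U_1,U_2$ be hyperbolic curves over a finitely generated field $K$ of characteristic zero, with $U_1$ not of type $(1,1)$. For every isomorphism $\Phi:\Pi_1^2\to\Pi_2^2$ over $G_K$, there is a unique $K$-isomorphism $f:U_1\to U_2$ with $f_*=\Phi_*$.
\end{theorem}

In characteristic $p$, the relative Frobenius $U\to U^{(p)}$ identifies the tame fundamental groups over $G_K$, so Frobenius twists cannot be avoided. We call $U$ \emph{isotrivial} if $\ol U$ can be defined over $\ol\F_p$.

\begin{theorem}\label{thm:p}
Let $U_1,U_2$ be hyperbolic curves over a finitely generated field $K$ of characteristic $p>0$, with $U_1$ neither isotrivial nor of type $(1,1)$. For every isomorphism $\Phi:\Pi_1^2\to\Pi_2^2$ over $G_K$, there are integers $a,b\geq0$ and a $K$-isomorphism $U_1^{(p^a)}\to U_2^{(p^b)}$ inducing $\Phi_*$.
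\end{theorem}

Reducing to finite fields and lifting isomorphisms back is the strategy of Tamagawa and Stix. In \cite{Yam24} this reduction costs two steps of the derived series. Proposition \ref{prop:sp} carries it out at no cost.

\subsection{Application: The least number of steps}

\begin{cor}\label{cor:steps}
Let $U_1,U_2$ be hyperbolic curves over a finitely generated field $K$ of characteristic zero.
\begin{enumerate}
\item If $\Pi_1^m\cong\Pi_2^m$ over $G_K$, then $U_1\cong U_2$ over $K$, provided that $m\geq3$, or that $m=2$ and $U_1$ is not of type $(1,1)$.
\item There are non-isomorphic curves of type $(1,1)$ over a number field with $\Pi_1^2\cong\Pi_2^2$ over $G_K$.
\item There are non-isomorphic curves of type $(0,4)$ over $\Q$ with $\Pi_1^1\cong\Pi_2^1$ over $G_\Q$.
\end{enumerate}
\end{cor}

Assertion (2) rests on a computation of Chen--Deligne \cite{CD}, which we reprove in the form needed. Assertion (3) is well known and is included to show that the bounds are sharp.

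\subsection*{Organization}
Section \ref{sec:prelim} collects facts on first homology and class field theory. Section \ref{sec:alex} introduces the twisted Alexander modules, and Section \ref{sec:points} uses them to match cusps and closed points. Theorem \ref{thm:finite} is proved in Section \ref{sec:regular}, and Theorems \ref{thm:zero} and \ref{thm:p} in Section \ref{sec:fg}. Section \ref{sec:app} proves Corollary \ref{cor:steps}.

\section{First homology and regularities}\label{sec:prelim}

\subsection{First homology}
Let $U=X-S$ be a hyperbolic curve of type $(g,r)$ over $K$, and let $J$ be the Jacobian of $X$. The points of $S(\ol K)$ are called \emph{cusps}. Each cusp $s$ has a procyclic inertia subgroup $I_s\subset A=A(U)$. For a prime $\ell\neq\operatorname{char}K$, the pro-$\ell$ part $A_\ell$ of $A$ fits into a Galois-equivariant exact sequence
\begin{equation}\label{eq:weight}
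0\to W_\ell\to A_\ell\to T_\ell J\to0.
\end{equation}
Here $W_\ell=0$ if $r=0$. Otherwise $W_\ell$ is the quotient of $\Z_\ell(1)^{S(\ol K)}$ by the diagonal, and the factor indexed by $s$ maps onto the pro-$\ell$ part of $I_s$. If $\operatorname{char}K=p>0$, then the $I_s$ have trivial pro-$p$ part, and $A_p$ is free over $\Z_p$ of rank equal to the $p$-rank of $J$.

In particular, $I_s=0$ if $r=1$. If $r=2$, the two subgroups $I_s$ are equal. If $r\geq3$, they are nontrivial and intersect pairwise trivially.

\begin{lemma}\label{lem:faithful}
A $\ol K$-automorphism of $\ol U$ acting trivially on $A_\ell$, for some $\ell\neq\operatorname{char}K$, is the identity.
\end{lemma}

\begin{proof}
It acts trivially on $T_\ell J$ and on $W_\ell$, so it fixes every cusp. If $g\geq2$, its Lefschetz number on $\ol X$ is $2-2g<0$, so it is the identity. If $g=1$, it is a translation with a fixed point. If $g=0$, it has three fixed points.
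\end{proof}

\subsection{Multipliers}
For $\sigma\in\Aut(\ol K)$, applying $\sigma$ to coordinates gives an isomorphism of schemes $\ol U\to\ol U^\sigma$. A \emph{$\sigma$-linear isomorphism} is a composite of this map with a $\ol K$-isomorphism. Every isomorphism of schemes between curves over $\ol\F_p$ is $\sigma$-linear for a unique $\sigma$.

Put $d=g+\max(r-1,0)>0$. The Weil pairing and \eqref{eq:weight} identify $\det A_\ell$ with $\Z_\ell(d)$ up to sign. Hence $(\det A_\ell)^{\otimes2}=\Z_\ell(2d)$ canonically, and compatibly with specialization. If $U_1$ and $U_2$ have the same type, an isomorphism $\alpha:A_1\to A_2$ therefore has a \emph{multiplier}
\[\delta(\alpha)=(\det\alpha)^2\in\prod_{\ell\neq\operatorname{char}K}\Z_\ell^\times.\]
Let $\chi$ be the cyclotomic character. A $\sigma$-linear isomorphism $f$ satisfies
\begin{equation}\label{eq:mult}
\delta(f_*)=\chi(\sigma)^{2d}.
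\end{equation}
The relative Frobenius $U\to U^{(p)}$ has multiplier $p^{2d}$.

Every automorphism of $\ol\F_p$ is $\Fr^e$ for a unique $e\in\wh\Z$, where $\Fr(x)=x^p$, and $\chi(\Fr^e)=p^e$. The character $\chi$ is injective on $\Aut(\ol\F_p)$, and $\wh\Z$ is torsion-free. So \emph{over $\ol\F_p$, the multiplier of a $\sigma$-linear isomorphism determines $\sigma$}.

\subsection{Class field theory}\label{ss:cft}
Let $K=k$ be finite with $q$ elements. Write $k_n$ for its extension of degree $n$, and $F\in G_k$ for the $q$-power Frobenius. An element of $\Pi^1$ has \emph{degree $n$} if it maps to $F^n$. Let $\Pi^1_{(n)}\subset\Pi^1$ be the preimage of $G_{k_n}$.

Let $\cP_n$ be the group of divisors on $U\otimes k_n$, modulo the divisors of functions equal to $1$ on $S$. The analogous group over $\ol k$ is $\cP=\bigcup_n\cP_n$. Put $T=\ker(\cP\to\Pic\ol X)$. If $r>0$, the map $[\dv h]\mapsto(h(s))_s$ identifies $T$ with the quotient of $(\ol k^\times)^{S(\ol k)}$ by the diagonal. Let $\iota_s:\ol k^\times\to T$ be the map given by the factor indexed by $s$; it is injective if $r\geq2$. We use the following standard facts (cf.\ \cite[Chapter VI]{Serre}).

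\begin{enumerate}
\item[(C1)] Sending a closed point to its Frobenius element identifies $\cP_n$ with the subgroup of $(\Pi^1_{(n)})^{\ab}$ lying over the integral powers of $F^n$. The degree-zero part is the finite group $A/(F^n-1)A$. Dividing by the inertia subgroups gives the same statement for $\Pic(X\otimes k_n)$.
\item[(C2)] The inclusion $\cP_n\subset\cP_{nm}$ is the transfer.
\item[(C3)] If all cusps are $k_n$-rational, the image of $I_s$ in $\cP_n$ is $\iota_s(k_n^\times)$.
\end{enumerate}

By (C1) and (C2), an isomorphism $\phi:\Pi_1^1\to\Pi_2^1$ over $G_k$ induces a degree-preserving isomorphism
\[\psi:\cP(U_1)\to\cP(U_2).\]

The map $U(\ol k)\to\cP$ is injective. This is clear if $g\geq1$. If $g=0$, it holds because a function of degree one separates any two cusps. We regard $U(\ol k)$ as a subset of $\cP$, and, when $g\geq1$, we regard $X(\ol k)$ as a subset of $\Pic\ol X$.

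\section{Twisted Alexander modules}\label{sec:alex}

\subsection{Definition and invariance}
Let $K$ be any field, and fix a prime $\ell\neq\operatorname{char}K$. Call a subgroup $B\subset A$ \emph{admissible} if it is open and $G_K$-stable. Admissible subgroups form a basis of neighborhoods of $0$. Let $\Delta_B\subset\Delta$ be the preimage of $B$, and let $V_B\to\ol U$ be the corresponding abelian cover.

\begin{defn}
The \emph{twisted Alexander module} of $B$ is
\[H_B=(\Delta_B^{\ab})_\ell\otimes_{\Z_\ell}\Q_\ell=H_1(V_B,\Q_\ell).\]
Conjugation makes it a representation of $\Pi^1/B$. The \emph{twisted Alexander polynomial} of $\gamma\in\Pi^1$ is $\det(t-\gamma\mid H_B)$.

An isomorphism $\phi:\Pi_1^1\to\Pi_2^1$ over $G_K$ is \emph{$\ell$-compatible} if, for every admissible $B\subset A_1$, the representations $H_B$ and $H_{\phi(B)}$ are isomorphic via $\phi$.
\end{defn}

By Shapiro's lemma, $H_B$ is the first homology of $\Delta$ twisted by the regular representation of $A/B$. The next statement is the analogue of the invariance of completed Alexander modules in \cite[Section 3.2]{CMUY}.

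\begin{prop}\label{prop:alex}
An isomorphism $\Phi:\Pi_1^2\to\Pi_2^2$ over $G_K$ induces an isomorphism $\phi:\Pi_1^1\to\Pi_2^1$ which is $\ell$-compatible for every $\ell\neq\operatorname{char}K$.
\end{prop}

\begin{proof}
Since $\Delta_B\supset\Delta^{[1]}$, the closed commutator subgroup of $\Delta_B$ contains $\Delta^{[2]}$. So $\Delta_B^{\ab}$ is the abelianization of the subgroup $\Delta_B/\Delta^{[2]}$ of $\Pi^2$. The map $\Phi$ carries this subgroup to the corresponding one for $\phi(B)$, and respects conjugation.
\end{proof}

\subsection{Twisted Lefschetz numbers}
Let $K=k$ be finite, let $B$ be admissible, and let $\gamma\in\Pi^1$ have degree $n>0$. The closed subgroup of $\Pi^1/B$ generated by $\gamma$ maps isomorphically onto $G_{k_n}$. It therefore defines a cover $V_{B,\gamma}\to U\otimes k_n$, which is a $k_n$-form of $V_B$. Let $Y_{B,\gamma}$ be its smooth compactification. Let $W_B\subset H_B$ be the span of the inertia subgroups of the cusps of $V_B$.

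\begin{lemma}\label{lem:lefschetz}
{\rm (1)} The roots of the twisted Alexander polynomial of $\gamma$ are algebraic numbers. Those on $W_B$ have absolute value $q^n$, and those on $H_B/W_B$ have absolute value $q^{n/2}$.

{\rm (2)} We have $\#Y_{B,\gamma}(k_n)=1+q^n-\tr(\gamma\mid H_B/W_B)$. If $r>0$, then $V_{B,\gamma}$ has $1+q^{-n}\tr(\gamma\mid W_B)$ rational cusps.

{\rm (3)} If $r>0$, an element $a\in A$ fixes exactly $1+\tr(a\mid W_B)$ cusps of $V_B$.
\end{lemma}

\begin{proof}
The element $\gamma$ acts on $H_B$ as the Frobenius of $V_{B,\gamma}$. Apply \eqref{eq:weight} to this curve. The assertions on $H_B/W_B$ are Weil's theorems. If $r>0$, then $W_B\oplus\Q_\ell(1)$ is the permutation representation on the cusps, tensored with $\Q_\ell(1)$. This gives the remaining assertions.
\end{proof}

\section{Cusps and closed points are profinitely detected}\label{sec:points}

In this section $U_1,U_2$ are hyperbolic curves over a finite field $k$, and $\phi:\Pi_1^1\to\Pi_2^1$ is $\ell$-compatible for some $\ell\neq\operatorname{char}k$. By Lemma \ref{lem:lefschetz}\,(1), the isomorphism $H_B\cong H_{\phi(B)}$ carries $W_B$ onto $W_{\phi(B)}$.

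\subsection{Cusps}

\begin{lemma}\label{lem:cusps}
The curves $U_1$ and $U_2$ have the same type $(g,r)$. If $r\geq2$, there is a bijection $s\mapsto s'$ between their cusps with $\phi(I_s)=I_{s'}$.
\end{lemma}

\begin{proof}
If $r=0$, all $W_B$ vanish. If $r\geq2$, then $W_A\neq0$. If $r=1$, then $g\geq1$ and $V_{\ell A}$ has $\ell^{2g}$ cusps, so $W_{\ell A}\neq0$. Thus $U_1$ is proper if and only if $U_2$ is. Now $2g=\dim H_A/W_A$, and $r=1+\dim W_A$ in the affine case. So the types agree.

Let $r\geq2$. An element $a\in A$ fixes a cusp of $V_B$ if and only if it lies in $\bigcup_s(I_s+B)$. By Lemma \ref{lem:lefschetz}\,(3), these sets correspond under $\phi$. Intersecting over all $B$, we see that $\phi$ matches the unions $\bigcup_sI_s$ for the two curves. By considering a topological generator, each $\phi(I_s)$ lies in some $I_{s'}$, and likewise for $\phi^{-1}$. If $r\geq3$, no $I_s$ is contained in another, so $s\mapsto s'$ is a bijection and $\phi(I_s)=I_{s'}$. If $r=2$, the two inertia subgroups of each curve coincide, and either bijection will do.
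\end{proof}

By (C3), the isomorphism $\psi$ of Section \ref{ss:cft} carries $T(U_1)$ onto $T(U_2)$; these groups are trivial if $r\leq1$. So $\psi$ descends to an isomorphism
\[\ol\psi:\Pic\ol X_1\to\Pic\ol X_2.\]

\subsection{Closed points}

\begin{prop}\label{prop:points}
We have $\psi(U_1(\ol k))=U_2(\ol k)$. If $g\geq1$, we also have $\ol\psi(X_1(\ol k))=X_2(\ol k)$.
\end{prop}

\begin{proof}
Work first with one curve. Put $B=(F^n-1)A$, so that $\Pi^1_{(n)}/B=(\Pi^1_{(n)})^{\ab}$. Let $c\in\cP_n$ be a divisor class of degree one, and lift it to an element $\gamma\in\Pi^1$ of degree $n$. The cover $V_{B,\gamma}\to U\otimes k_n$ is Galois with group $A/B$. A point $x\in U(k_n)$ splits completely in it if its Frobenius element is $c$. Otherwise there is no rational point above $x$. Hence
\[\#V_{B,\gamma}(k_n)=[A:B]\cdot\#\{x\in U(k_n): [x]=c\}.\]
By Lemma \ref{lem:lefschetz}\,(2), the left side is unchanged when $(U_1,B,\gamma)$ is replaced by $(U_2,\phi(B),\phi(\gamma))$. So $c$ is the class of a point of $U_1(k_n)$ if and only if $\psi(c)$ is the class of a point of $U_2(k_n)$. Letting $n$ vary proves the first assertion.

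For the second, take $B=(F^n-1)A+\sum_sI_s$. These subgroups correspond under $\phi$ by Lemma \ref{lem:cusps}. Now $Y_{B,\gamma}\to X\otimes k_n$ is \'etale, and the same count applies with $Y_{B,\gamma}$, $X$ and $\Pic(X\otimes k_n)$.
\end{proof}

Thus $\psi$ can be applied point by point to divisors on $\ol U_1$, compatibly with its action on classes.

\begin{lemma}\label{lem:values}
Suppose that $r\geq2$. There is an automorphism $u$ of the group $\ol k^\times$ with the following property. If a function $h$ on $\ol X_1$ has its divisor supported in $\ol U_1$, then $\psi(\dv h)$ is the divisor of a function $h'$, and
\[\frac{h'(s')}{h'(t')}=u\Bigl(\frac{h(s)}{h(t)}\Bigr)\qquad\text{for all cusps }s,t.\]
\end{lemma}

\begin{proof}
By (C3) and Lemma \ref{lem:cusps}, we have $\psi\circ\iota_s=\iota_{s'}\circ u_s$ for some $u_s\in\Aut(\ol k^\times)$. Applying $\psi$ to the relation $\prod_s\iota_s(c)=1$ shows that $u_s(c)$ does not depend on $s$. Call this automorphism $u$. The class of $\dv h$ is $\prod_s\iota_s(h(s))$, so that of $\psi(\dv h)$ is $\prod_s\iota_{s'}(u(h(s)))$. This is the assertion.
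\end{proof}

\section{Isomorphisms over finite fields are regular}\label{sec:regular}

We prove the following statement, from which Theorem \ref{thm:finite} will follow.

\begin{theorem}\label{thm:regular}
Let $U_1,U_2$ be hyperbolic curves over a finite field $k$, with $U_1$ not of type $(1,1)$. Let $\phi:\Pi_1^1\to\Pi_2^1$ be $\ell$-compatible for some $\ell\neq\operatorname{char}k$. Then there is an isomorphism of schemes $f:\ol U_1\to\ol U_2$ with $f_*=\phi|_{A_1}$.
\end{theorem}

The main task is to find an isomorphism of schemes $f$ which agrees with $\psi$ on $U_1(\ol k)$. We do this according to the genus.

\subsection{A criterion for additivity}

\begin{lemma}\label{lem:tori}
Let $u$ be an automorphism of the group $\ol k^\times$, extended to a permutation of $\PP^1(\ol k)$ fixing $0$ and $\infty$. Let $\mu,\nu\in\PGL_2(\ol k)$, where $\mu$ does not preserve the set $\{0,\infty\}$. If $u\circ\mu=\nu\circ u$ outside a finite set, then exactly one of $u$ and $1/u$ is a field automorphism.
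\end{lemma}

\begin{proof}
Let $D\subset\PGL_2(\ol k)$ be the diagonal torus. Recall that a subgroup generated by closed connected subgroups is closed and connected. The closed connected subgroups properly containing $D$ are the two Borel subgroups containing $D$ and the whole group.

Let $\Gamma$ be the set of $\gamma\in\PGL_2(\ol k)$ such that $u\gamma u^{-1}$ agrees, outside a finite set, with some $\rho(\gamma)\in\PGL_2(\ol k)$. Then $\Gamma$ is a subgroup and $\rho$ is an injective homomorphism. The group $\Gamma$ contains $D$, and $\rho$ sends $z\mapsto az$ to $z\mapsto u(a)z$. It also contains $\mu^{-1}D\mu\neq D$, and hence a Borel subgroup containing $D$. Since it contains $z\mapsto1/z$, it contains both such subgroups. In particular, it contains the affine group $N=\{z\mapsto az+b\}$.

The group $N$ is generated by conjugates of $D$, so $\rho(N)$ is closed and connected. It is also solvable and non-abelian, and it contains $D$. Hence it is one of the two Borel subgroups containing $D$. Replacing $u$ by $1/u$ if necessary, we may assume that $\rho(N)=N$.

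Then $\rho$ preserves the commutator subgroup of $N$, which is the group of translations. So it sends $z\mapsto z+b$ to $z\mapsto z+\beta(b)$, where $\beta$ is additive and injective. Conjugation by $D$ gives $\beta(ab)=u(a)\beta(b)$. Thus $u(a)=\beta(a)/\beta(1)$ is additive. Finally, $u$ and $1/u$ cannot both be field automorphisms, since inversion on $\ol k$ is not additive.
\end{proof}

\subsection{Genus zero}\label{ss:g0}
Here $r\geq3$. Given distinct cusps $s,t$, choose a coordinate $z$ on $\ol X_1$ with its zero at $s$ and its pole at $t$. Choose $z'$ on $\ol X_2$ in the same way for $s',t'$. For $x,y\in U_1(\ol k)$, the function
\[h=\frac{z-z(x)}{z-z(y)}\]
has divisor $x-y$, and $h(s)/h(t)=z(x)/z(y)$. Lemma \ref{lem:values} gives $z'(\psi x)/z'(\psi y)=u(z(x)/z(y))$. After rescaling $z'$, we obtain
\begin{equation}\label{eq:g0}
z'\circ\psi=u\circ z\quad\text{on }U_1(\ol k).
\end{equation}

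Do this for two pairs $(s,t_1)$ and $(s,t_2)$, obtaining coordinates $z_1,z_1',z_2,z_2'$. Lemma \ref{lem:tori} applies with $\mu=z_2\circ z_1^{-1}$ and $\nu=z_2'\circ(z_1')^{-1}$. So $u$ or $1/u$ is a field automorphism $\sigma$. By \eqref{eq:g0}, $\psi$ agrees on $U_1(\ol k)$ with a $\sigma$-linear isomorphism $f:\ol X_1\to\ol X_2$. It carries $\ol U_1$ onto $\ol U_2$ by Proposition \ref{prop:points}.

\subsection{Genus one}
Here $r\geq2$. There may be only two cusps, so we use translations to produce more points of evaluation. Fix distinct cusps $s,t$. For $b\in\Pic^0\ol X_1$, write $b'=\ol\psi(b)$, so that $\ol\psi(x+b)=\ol\psi(x)+b'$ for all points $x$.

Let $h$ be a function whose divisor avoids $S_1+b$, and let $h'$ have divisor $\ol\psi(\dv h)$. Applying Lemma \ref{lem:values} to $x\mapsto h(x+b)$ gives
\begin{equation}\label{eq:translate}
\frac{h'(s'+b')}{h'(t'+b')}=u\Bigl(\frac{h(s+b)}{h(t+b)}\Bigr).
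\end{equation}

For $a\in\Pic^2\ol X_1$, let $\pi_a:\ol X_1\to\PP^1$ be a map of degree two whose fibers are the effective divisors in the class $a$. Let $\pi_a':\ol X_2\to\PP^1$ be such a map for $\ol\psi(a)$. The bijection $\ol\psi$ sends fibers to fibers. So there is a permutation $\theta_a$ of $\PP^1(\ol k)$ with $\pi_a'\circ\ol\psi=\theta_a\circ\pi_a$.

For all but finitely many $b$, we have $\pi_a(s+b)\neq\pi_a(t+b)$ and $\pi_a'(s'+b')\neq\pi_a'(t'+b')$. For such $b$, let $z_b$ and $z_b'$ be coordinates on $\PP^1$ whose zero and pole are these respective pairs. Apply \eqref{eq:translate} to
\[h=\frac{z_b\circ\pi_a-z_b(c_1)}{z_b\circ\pi_a-z_b(c_2)},\qquad c_1,c_2\notin\pi_a(S_1+b).\]
As in Section \ref{ss:g0}, after rescaling $z_b'$ we obtain
\[z_b'\circ\theta_a=u\circ z_b\quad\text{outside a finite set}.\]
Choose two values of $b$ for which the sets $\{\pi_a(s+b),\pi_a(t+b)\}$ differ. Lemma \ref{lem:tori} then shows that $u$ or $1/u$ is a field automorphism $\sigma$. Hence, for every $a$, the permutation $\theta_a$ agrees outside a finite set with a $\sigma$-linear automorphism of $\PP^1$.

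Replace $\ol X_1$ by $\ol X_1^\sigma$, and change the $\pi_a$ by M\"obius transformations. We may then assume that $\pi_a'\circ\ol\psi=\pi_a$ outside a finite set. Take two classes $a\neq\tilde a$. The functions $\pi_a$ and $\pi_{\tilde a}$ generate distinct subfields of index two in the function field, so together they generate the whole field. Thus $(\pi_a,\pi_{\tilde a})$ is birational onto its image in $\PP^1\times\PP^1$, and so is $(\pi_a',\pi_{\tilde a}')$. The two images share infinitely many points, so they coincide.

This gives an isomorphism $f:\ol X_1\to\ol X_2$ which agrees with $\ol\psi$ outside a finite set. Both maps extend to homomorphisms of Picard groups, and any cofinite set of points generates $\Pic\ol X_1$. So they agree everywhere. By Proposition \ref{prop:points}, $f$ carries $\ol U_1$ onto $\ol U_2$.

\subsection{Higher genus}
We use the following theorem, conjectured by Bogomolov--Korotiaev--Tschinkel \cite{BKT}.

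\begin{theorem}[Zilber \cite{Zil}; see also \cite{BV}]\label{thm:zilber}
Let $C_1,C_2$ be smooth projective curves of genus at least two over $\ol\F_p$, embedded in their Jacobians $J_1,J_2$ by choices of base points. Let $\alpha:J_1(\ol\F_p)\to J_2(\ol\F_p)$ be an isomorphism of groups with $\alpha(C_1(\ol\F_p))=C_2(\ol\F_p)$. Then $\alpha$ is the composite of the map $J_1\to J_1^\sigma$ given by some $\sigma\in\Aut(\ol\F_p)$ and a bijective isogeny $J_1^\sigma\to J_2$.
\end{theorem}

Let $g\geq2$, and choose base points $x_0\in X_1(\ol k)$ and $\ol\psi(x_0)$. By Proposition \ref{prop:points}, Theorem \ref{thm:zilber} applies to the restriction of $\ol\psi$ to $\Pic^0$. The isogeny restricts to a bijective morphism $\ol X_1^\sigma\to\ol X_2$. Such a morphism is a power of the relative Frobenius followed by an isomorphism. Absorbing this power into $\sigma$, we see that $\ol\psi$ agrees on points with an isomorphism of schemes $f:\ol X_1\to\ol X_2$. Again $f(\ol U_1)=\ol U_2$.

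\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:regular}]
In each case we have found an isomorphism of schemes $f:\ol U_1\to\ol U_2$ which agrees with $\psi$ on points. Since points generate $\cP$, the map $f$ induces $\psi$.

For all sufficiently divisible $n$, the map $f$ descends to an isomorphism of schemes $U_1\otimes k_n\to U_2\otimes k_n$. The resulting isomorphism of abelianized fundamental groups preserves the Frobenius elements of closed points. So, under (C1), it restricts to $\psi$ on $\cP_n$, as does $\phi$. Taking degree-zero parts gives
\[f_*\equiv\phi|_{A_1}\pmod{(F^n-1)A_2}.\]
These subgroups have trivial intersection, because every finite Galois quotient of $A_2$ is fixed by some $F^n$. Hence $f_*=\phi|_{A_1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Proposition \ref{prop:alex} and Theorem \ref{thm:regular} give an isomorphism $f$ with $f_*=\Phi_*$. By \eqref{eq:mult}, any two such isomorphisms are $\sigma$-linear for the same $\sigma$, so they are equal by Lemma \ref{lem:faithful}. Since $\Phi_*$ is $G_k$-equivariant, every Galois conjugate of $f$ also induces $\Phi_*$. Hence $f$ commutes with $G_k$ and descends.
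\end{proof}

\section{The metabelian quotient determines the curve}\label{sec:fg}

\subsection{Specialization is profinitely detected}
Let $O$ be a complete discrete valuation ring with fraction field $L$ and finite residue field $k$ of characteristic $p$. Let $I_L\subset G_L$ be the inertia group. Suppose that a hyperbolic curve $U/L$ has \emph{good reduction}: the pair $(X,S)$ extends to a smooth projective curve over $O$ with a finite \'etale divisor. Let $U_k$ be the special fiber.

We recall the specialization theorem \cite[Expos\'e XIII]{SGA1}. There is a surjection $\pi_1^t(U)\to\pi_1^t(U_k)$ over $G_L\to G_k$, which is also surjective on geometric fundamental groups. For each connected tame cover of $\ol U_k$ and each $\ell\neq p$, it induces an isomorphism from the $\ell$-adic first homology of the corresponding cover of $\ol U$ to that of the given cover.

\begin{prop}\label{prop:sp}
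Let $U_1,U_2$ be hyperbolic curves over $L$ with good reduction. If $\operatorname{char}L=p$, suppose that each of them has the same $p$-rank as its special fiber. Then every isomorphism $\Phi:\Pi^2_1\to\Pi^2_2$ over $G_L$ descends to an isomorphism $\Pi^1(U_{1,k})\to\Pi^1(U_{2,k})$ over $G_k$, which is $\ell$-compatible for every $\ell\neq p$.
\end{prop}

\begin{proof}
For one curve $U$, put
\[A^\circ=\ker\bigl(A(U)\to A(U_k)\bigr),\qquad \mathcal N=\ker\bigl(\Pi^1(U)\to\Pi^1(U_k)\bigr).\]
We describe both groups in terms that $\Phi$ preserves.

\smallskip
\emph{The group $A^\circ$.} It lies in $A(U)_p$. If $\operatorname{char}L=p$, it is trivial, since $A(U)_p\to A(U_k)_p$ is a surjection of free $\Z_p$-modules of equal rank.

Let $\operatorname{char}L=0$. We claim that $A^\circ$ is the common kernel in $A(U)_p$ of the $I_L$-invariant homomorphisms $A(U)_p\to\Z_p$. Such a homomorphism kills $W_p$, on which $I_L$ acts by the cyclotomic character. So it factors through $T_pJ$. Tate's theorem \cite[Theorem 4]{Tate} says that the Tate module functor on $p$-divisible groups is fully faithful over a complete discrete valuation ring of mixed characteristic. We apply it over the completed maximal unramified extension of $O$. It shows that the invariant homomorphisms form a module whose rank is the height of the \'etale part of $J[p^\infty]$, that is, the $p$-rank of the special fiber. This module contains $\Hom(A(U_k)_p,\Z_p)$ as a saturated submodule of the same rank. So the two are equal, and the claim follows.

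In both cases $\Phi_*(A_1^\circ)=A_2^\circ$.

\smallskip
\emph{The group $\mathcal N$.} Fix $\ell\neq p$. The admissible subgroups $B\supset A^\circ$ correspond to the admissible subgroups $B/A^\circ$ of $A(U_k)$. The specialization theorem gives an isomorphism
\begin{equation}\label{eq:sp}
H_B\cong H_{B/A^\circ},
\end{equation}
equivariant for $\Pi^1(U)\to\Pi^1(U_k)$. We claim that
\[\mathcal N=\{\gamma\in\Pi^1(U):\gamma\text{ lies over }I_L\text{ and acts trivially on }H_B\text{ for all admissible }B\supset A^\circ\}.\]
The inclusion from left to right follows from \eqref{eq:sp}. Conversely, let $\gamma$ belong to the right side. Its image $\ol\gamma$ lies in $A(U_k)$. It acts on each hyperbolic curve $V_{B/A^\circ}$ as a deck transformation which is trivial on $\ell$-adic first homology. By Lemma \ref{lem:faithful}, $\ol\gamma\in B/A^\circ$ for every such $B$. Hence $\ol\gamma=1$.

By Proposition \ref{prop:alex}, this description is preserved by $\Phi$. So $\Phi$ descends to the special fibers. The descended map is $\ell$-compatible by Proposition \ref{prop:alex} and \eqref{eq:sp}.
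\end{proof}

\subsection{Spreading out}\label{ss:spread}
Let $K$ be an infinite finitely generated field. Let $U_1,U_2$ be hyperbolic curves over $K$, and let $\Phi:\Pi^2_1\to\Pi^2_2$ be an isomorphism over $G_K$. Choose an integral scheme $Z$ with function field $K$, smooth and of finite type over $\Z$ or $\F_p$ according to the characteristic. After shrinking $Z$, we may assume the following.

\begin{itemize}
\item Both pairs $(X_i,S_i)$ extend to smooth projective curves over $Z$ with finite \'etale divisors.
\item If $\operatorname{char}K=p>0$, the $p$-ranks of the fibers of each family are constant.
\item The scheme $\mathcal I$ of isomorphisms between the two pairs is finite \'etale over $Z$, possibly empty.
\end{itemize}
For the last item, $\mathcal I$ is finite and unramified by \cite{DM,Knu}, so generic flatness applies.

Let $x\in Z$ be a closed point, with residue field $k(x)$ of characteristic $p_x$. Put $O=W(k(x))$ if $\operatorname{char}K=0$, and $O=k(x)[[t]]$ otherwise. There is a point of $Z(O)$ which reduces to $x$ and whose generic point is that of $Z$. Indeed, choose \'etale coordinates near $x$, lift their values at $x$ to elements of $O$ that are algebraically independent over the prime field, and apply Hensel's lemma. This embeds $K$ in $L=\operatorname{Frac}O$.

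The geometric tame fundamental group is invariant under extension of algebraically closed fields \cite[Expos\'e XIII]{SGA1}. So $\Pi^2(U_i\otimes L)=\Pi_i^2\times_{G_K}G_L$, and Proposition \ref{prop:sp} applies. In particular, \emph{$U_1$ and $U_2$ have the same type}, by Lemma \ref{lem:cusps}.

Assume from now on that this type is not $(1,1)$. Theorem \ref{thm:regular} gives an isomorphism $f_x$ between the geometric fibers at $x$, which induces the specialization of $\Phi_*$. Say that it is $\Fr^{e_x}$-linear, with $e_x\in\wh\Z$. By \eqref{eq:mult},
\begin{equation}\label{eq:ex}
\delta(\Phi_*)=p_x^{\,2de_x}\qquad\text{in }\prod_{\ell\neq p_x}\Z_\ell^\times.
\end{equation}

\begin{lemma}\label{lem:lift}
If $\delta(\Phi_*)=1$, there is a unique $K$-isomorphism $f:U_1\to U_2$ with $f_*=\Phi_*$.
\end{lemma}

\begin{proof}
By \eqref{eq:ex}, $e_x=0$ for every $x$. So $f_x$ is a geometric point of $\mathcal I$ above $x$. Since $\mathcal I$ is finite \'etale, this point lifts over the strict henselization of $O$. The lift gives an isomorphism $f$ defined over the separable closure of $K$. By compatibility with specialization, $f_*$ and $\Phi_*$ agree on the pro-$\ell$ part for every $\ell\neq p_x$.

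If $\operatorname{char}K>0$, specialization is an isomorphism on all of $A$, so $f_*=\Phi_*$. If $\operatorname{char}K=0$, repeat the construction at a point with a different residue characteristic. The two isomorphisms agree on the pro-$\ell$ part for a third prime $\ell$, so they are equal by Lemma \ref{lem:faithful}. Hence $f_*=\Phi_*$ here too.

Lemma \ref{lem:faithful} also gives uniqueness. Every Galois conjugate of $f$ induces $\Phi_*$, so $f$ is defined over $K$.
\end{proof}

\subsection{Characteristic zero}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
Let $N\geq1$. All but finitely many primes occur as $p_x$. By Dirichlet's theorem, we may choose $x$ with $p_x\equiv1\pmod N$. Then \eqref{eq:ex} gives $\delta(\Phi_*)\equiv1\pmod N$. As $N$ is arbitrary, $\delta(\Phi_*)=1$, and Lemma \ref{lem:lift} applies.
\end{proof}

\subsection{Positive characteristic}

\begin{proof}[Proof of Theorem \ref{thm:p}]
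The field $K$ is infinite, since $U_1$ is not isotrivial. By \eqref{eq:ex}, the exponent $e=e_x\in\wh\Z$ does not depend on $x$. Put $\sigma=\Fr^e$. We show that $e$ is an integer.

Let $M$ be the coarse moduli space over $\F_p$ of curves of type $(g,r)$, and let $m_i:Z\to M$ be the classifying maps. The isomorphisms $f_x$ give $m_2(x)=\sigma(m_1(x))$ for all $x\in Z(\ol\F_p)$. After shrinking $Z$, the map $m_1$ lands in an affine open subset of $M$, and then so does $m_2$. Since $U_1$ is not isotrivial, there is a regular function $j$ on this subset such that $j\circ m_1$ is transcendental over $\F_p$.

The image of $Z(\ol\F_p)$ under $(j\circ m_1,j\circ m_2)$ is a constructible subset of the plane. It lies in the graph of $\sigma$, so it is not dense. Its first projection is cofinite. Hence there is a nonzero polynomial $P(X,Y)$ such that $P(a,\sigma a)=0$ for all but finitely many $a\in\ol\F_p$.

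For each $n$, choose an integer $e_n\equiv e\pmod n$ with $|e_n|\leq n/2$. Suppose that $e_n\geq0$. The polynomial $P(T,T^{p^{e_n}})$ has degree at most $p^{n/2}\deg P$, and vanishes at all but a bounded number of elements of $\F_{p^n}$. For large $n$ it is therefore zero. Then $Y-X^{p^{e_n}}$ divides $P$, so $p^{e_n}\leq\deg P$. If $e_n<0$, the same argument applies to $P(T^{p^{-e_n}},T)$. Thus the sequence $e_n$ is bounded. Taking $n$ through the factorials shows that $e\in\Z$.

If $e\geq0$, replace $U_1$ by $U_1^{(p^e)}$. Otherwise replace $U_2$ by $U_2^{(p^{-e})}$. Since the relative Frobenius has multiplier $p^{2d}$, the resulting isomorphism has multiplier $1$. Lemma \ref{lem:lift}, applied to the new pair, completes the proof.
\end{proof}

\section{Application: The least number of steps}\label{sec:app}

In this section $K$ has characteristic zero. For a curve of type $(1,1)$, the group $\Delta$ is free profinite on two generators $x,y$, and $z=xyx^{-1}y^{-1}$ generates an inertia subgroup. Put $\sM=\Delta/\Delta^{[2]}$ and $\wh\Lambda=\wh\Z[[A]]$.

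The ring $\wh\Lambda$ is flat over $\Lambda=\Z[x^{\pm1},y^{\pm1}]$, being the product of the completions of $\Lambda$ at its maximal ideals (cf.\ \cite[Section 3.2]{CMUY}). So $x-1$ is not a zero divisor in $\wh\Lambda$, and the Koszul complex of $x-1,y-1$ over $\wh\Lambda$ is exact in positive degrees. By the profinite Magnus embedding, the Alexander module $\sM'=\Delta^{[1]}/\Delta^{[2]}$ is then free over $\wh\Lambda$ on $z$ (see also \cite{CD}). We write its elements as $z^\lambda$, with $\lambda\in\wh\Lambda$.

Let $\mathcal O\subset\Out(\sM)$ be the subgroup preserving the conjugacy class of the closed subgroup generated by $z$.

\begin{lemma}[cf.\ Chen--Deligne \cite{CD}]\label{lem:CD}
The group $\sM$ has trivial center, and $\mathcal O\to\Aut(A)$ is an isomorphism.
\end{lemma}

\begin{proof}
The group $A$ acts faithfully on $\sM'$, so a central element has the form $z^\lambda$. Then $(x-1)\lambda=0$, and $\lambda=0$.

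The endomorphisms of $\sM$ inducing the identity on $A$ are the maps
\[e_{a,b}:\ x\mapsto z^ax,\quad y\mapsto z^by\qquad(a,b\in\wh\Lambda).\]
Expanding the commutator shows that $e_{a,b}$ acts on $\sM'$ as multiplication by
\[\varepsilon=1+(1-y)a+(x-1)b.\]
So $e_{a,b}$ is an automorphism if and only if $\varepsilon$ is a unit.

Suppose that the class of $e_{a,b}$ lies in $\mathcal O$. Then $\varepsilon=c\alpha$ with $c\in\wh\Z^\times$ and $\alpha\in A$, and taking augmentations gives $c=1$. After composing with an inner automorphism, we may assume that $\varepsilon=1$. By exactness of the Koszul complex, $(a,b)=((1-x)\lambda,(1-y)\lambda)$ for some $\lambda$. So $e_{a,b}$ is conjugation by $z^\lambda$. This proves injectivity.

By Gasch\"utz's lemma, any automorphism of $A$ lifts to an automorphism $e$ of $\sM$. Write $e(z)=z^\theta$, where $\theta$ is a unit with augmentation $c$. The unit $c\theta^{-1}$ has augmentation $1$, so it is the factor $\varepsilon$ of some $e_{a,b}$. Then $e_{a,b}\circ e$ sends $z$ to $z^c$. This proves surjectivity.
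\end{proof}

\begin{prop}\label{prop:elliptic}
Let $E_1,E_2$ be elliptic curves over $K$, and put $U_i=E_i-\{0\}$. Then $\Pi_1^2\cong\Pi_2^2$ over $G_K$ if and only if $T_\ell E_1\cong T_\ell E_2$ as $G_K$-modules for every prime $\ell$.
\end{prop}

\begin{proof}
Since $A_i=\prod_\ell T_\ell E_i$, the condition is necessary. Conversely, identify both geometric metabelian quotients with $\sM$ as above. The outer Galois actions take values in $\mathcal O$. If $A_1\cong A_2$ as $G_K$-modules, these actions are conjugate in $\mathcal O$, by Lemma \ref{lem:CD}. Since $\sM$ has trivial center, $\Pi_i^2$ is the fiber product $\Aut(\sM)\times_{\Out(\sM)}G_K$. So the two extensions are isomorphic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:steps}]
(1) An isomorphism of the groups $\Pi^m_i$ over $G_K$ induces one of all lower quotients. By Theorem \ref{thm:zero}, it remains to treat the case where $m=3$ and $U_1$ has type $(1,1)$. Then $U_2$ also has type $(1,1)$, by Section \ref{ss:spread}. Write $U_i=E_i-\{0\}$.

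Multiplication by two gives a cover $V_1=E_1-E_1[2]\to U_1$, whose geometric fundamental group is $\Delta_{2A_1}$. The given isomorphism matches it with a geometrically connected cover $V_2\to U_2$ belonging to $2A_2$. Since $\Delta_{2A}\supset\Delta^{[1]}$, the second derived subgroup of $\Delta_{2A}$ contains $\Delta^{[3]}$. So we obtain $\Pi^2(V_1)\cong\Pi^2(V_2)$ over $G_K$. These curves have type $(1,4)$, and Theorem \ref{thm:zero} gives $V_1\cong V_2$.

Let $J'$ be the Jacobian of the compactification of $V_2$. Then $J'\cong E_1$. The cover $V_2\to U_2$ induces an isogeny $J'\to E_2$ with kernel $J'[2]$, so $J'\cong E_2$ as well. Hence $U_1\cong U_2$.

(2) Let $R=\Z[\sqrt{-5}]$, and let $\mathfrak a=(2,1+\sqrt{-5})$, which is not principal. The elliptic curves $E_1=\C/R$ and $E_2=\C/\mathfrak a$ have complex multiplication and are not isomorphic. Choose a number field $K$ over which both curves, and all homomorphisms between them, are defined. For each prime $\ell$, some element of $\mathfrak a$ generates $\mathfrak a\otimes\Z_\ell$. Multiplication by it is an isogeny $E_1\to E_2$ of degree prime to $\ell$. So $T_\ell E_1\cong T_\ell E_2$ for all $\ell$, and Proposition \ref{prop:elliptic} applies.

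(3) For $U=\PP^1-\{0,1,\infty,\lambda\}$ with $\lambda\in\Q-\{0,1\}$, a rational point gives $\Pi^1\cong\wh\Z(1)^3\rtimes G_\Q$. This does not depend on $\lambda$.
\end{proof}

\begin{remark}
Our theorems concern the map that $\Phi$ induces on $A$. We do not assert that $f$ induces $\Phi$ on all of $\Pi^2$. In positive characteristic, we have left aside the type $(1,1)$, and isotrivial curves over infinite fields.
\end{remark}

The proof uses abelian covers of all orders, and reduction at infinitely many places. This leaves the following question.

\begin{question}
Does Theorem \ref{thm:zero} remain true over $p$-adic fields, or with $\Delta$ replaced by its maximal pro-$\ell$ quotient for a single prime $\ell$?
\end{question}

\end{document}
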